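\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newcommand{\nnpar}[1]{\vskip 8pt\noindent{\scshape #1}\ }
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\cha}{\widehat{CH}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\pr}{pr}
\newcommand{\ddc}{dd^{c}}
\newcommand{\dc}{d^{c}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Dll}{\mathcal{D}_{\mathrm{l,ll}}}

\title{Arithmetic characteristic classes\\ of hermitian vector bundles of finite energy}
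\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We construct arithmetic characteristic classes for hermitian vector bundles that degenerate along a divisor, assuming only a bound for the metric and a one-sided bound for its curvature. These conditions pass to subbundles and quotients. For projective generic fibre, the construction extends that of Burgos Gil, Kramer and K\"uhn for log-singular metrics. Its range is optimal: it applies to a quasi-positive metric exactly when the determinant has finite energy, and otherwise an arithmetic Chern number diverges. The Hodge bundles of all polarized variations of Hodge structure with unipotent local monodromy, and all automorphic vector bundles, obtain classes in the original log-log arithmetic Chow ring.
\end{abstract}

\tableofcontents

\section{Introduction}

\nnpar{The main goal.}
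Burgos Gil, Kramer and K\"uhn attach arithmetic characteristic classes to log-singular hermitian vector bundles \cite[Theorem 4.1]{BKK}. Being log-singular is a condition on the metric and the connection matrix in a holomorphic frame, and on all their derivatives. As these authors point out, it is not inherited by subbundles or quotients. It also fails in general for Hodge metrics and for automorphic bundles that are not fully decomposed. We replace it by two inequalities, and we determine how far the resulting theory can go.

Let $X$ be a regular arithmetic variety whose complex manifold $X_\infty$ is projective, with K\"ahler form $\omega$. Let $D$ be an effective divisor on $X_\infty$ with complement $U$. Put $y=-\log\|s_D\|^2\ge e$ and $\ell=\log y$. Let $E$ be a vector bundle with a smooth metric $h_0$, and let $h$ be a smooth metric on $E|_U$ with curvature $K(h)$. We ask for a smooth proper function $u:U\to[1,\infty)$ and constants $C,N$ such that
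\begin{equation}\label{eq:intro}
\ddc u\le C\ell^N\omega,\qquad e^{-u}h_0\le h\le e^{u}h_0,\qquad K(h)\le 2C\ell^N\omega-\ddc u ,
\end{equation}
the last inequality being in the sense of Griffiths. We call $h$ \emph{tame} if one can take $u=O(y^\alpha)$ with $\alpha<1/2$. We say that $h$ has \emph{finite energy} if one can take $N=0$ and $-u$ of finite Monge--Amp\`ere energy. For instance, a semipositive or seminegative metric on $E|_U$ has both properties as soon as it lies between $y^{-A}h_0$ and $y^Ah_0$ for some $A$.

\nnpar{Background results.}
Mumford \cite{Mu} proved that the Chern forms of a good metric represent the Chern classes. The same was proved for Hodge bundles by Cattani, Kaplan and Schmid \cite{CKS}, and for their subquotients by Koll\'ar \cite{Ko}. Chern currents of singular metrics with a one-sided curvature bound were studied in \cite{LRRS} and by Xia \cite{Xi}, who names the lack of a Bott--Chern theory as an obstacle to arithmetic applications.

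For \emph{line bundles}, arithmetic intersection numbers are known far beyond the log-singular case. See Bost \cite{Bo} and Moriwaki \cite{Mo}, and, for metrics of finite energy, Berman and Freixas \cite{BF}, Burgos Gil and Kramer \cite{BK}, and Cai and Gubler \cite{CG}. Maillot \cite{Ma} built an arithmetic Chow ring for integrable continuous metrics on line bundles. Recently Gao \cite{Ga1,Ga2} defined tautological Chern classes for integrable adelic vector bundles on projective varieties, again with continuous metrics. For degenerating metrics in higher rank, the most general construction known to us is still that of \cite{BKK}.

\nnpar{Arithmetic characteristic classes.}
As in \cite{BKK}, we correct the Gillet--Soul\'e class of $(E,h_0)$ by the Bott--Chern form of the pair $(h_0,h)$. We regard this form as a current modulo $\Img\partial+\Img\bar\partial$ and establish two facts about it. It is equivalent to a combination of fibre integrals of mixed Monge--Amp\`ere expressions, which allows us to multiply such currents. It is also a limit of Bott--Chern forms of smooth metrics, which allows us to carry over the identities of the smooth theory.

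The passage through Segre forms goes back to \cite{Mou} for smooth metrics, and it is used for singular ones in \cite{LRRS,Xi}. Our estimates are variants of the Chern--Levine--Nirenberg inequalities and of arguments of Guedj and Zeriahi \cite{GZ}.

\nnpar{Discussion of results.}
The following statement collects what we prove.

\begin{theorem}\label{thm:intro}
\begin{enumerate}[(i)]
\item Tame metrics, and metrics of finite energy, are stable under direct sums, tensor products, duals, subbundles and quotients. Tame metrics are stable under pull-back, and they include all log-singular and all good metrics.
\item Each of the two classes has arithmetic characteristic classes in a ring that contains $\cha^*(X)_{\mathbb Q}$ and fits into the usual exact sequences. They satisfy the identities of Gillet and Soul\'e, including the formula for short exact sequences. If $D$ has normal crossings, the ring for tame metrics contains the ring $\cha^*(X,\Dll)_{\mathbb Q}$ of \cite{BKK}, and the classes extend those of \cite{BKK}.
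\item A quasi-positive metric has finite energy if and only if its determinant does. If it does not, an arithmetic Chern number diverges. The condition $\alpha<1/2$ cannot be relaxed to $\alpha=1/2$, and the curvature bound cannot be omitted.
\item Hodge bundles of polarized variations of Hodge structure with unipotent local monodromy, and arbitrary automorphic bundles with invariant metrics, belong to both classes. Their characteristic classes lie in $\cha^*(X,\Dll)_{\mathbb Q}$.
\end{enumerate}
\end{theorem}

We treat both classes because finite energy is the optimal condition, whereas tameness is preserved by all morphisms. Stability under extensions, which is also mentioned in \cite{BKK}, is incompatible with the integrability of Chern forms (example \ref{ex:ext}).

In one respect our setting is narrower than that of \cite{BKK}: we need $X_\infty$ to be projective, so we do not allow arbitrary singularities along a further boundary. We also make no claim about mixed Shimura varieties, where Chern--Weil theory fails on a fixed compactification (see \cite{BK}).

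\nnpar{Outline of paper.}
Section \ref{sec:forms} contains the analysis of singular forms, and section \ref{sec:chow} the construction of the rings. Section \ref{sec:bc} deals with metrics and their Bott--Chern forms. The main theorem and its optimality are proved in section \ref{sec:classes}. Hodge bundles and automorphic bundles are the subject of section \ref{sec:hodge}.

\section{Gauges and admissible differential forms}\label{sec:forms}

We measure singular forms with hermitian metrics of the shape that appears in \eqref{eq:intro}. We first bound the volume of these metrics near $D$. We then deduce that one may integrate by parts.

\subsection{Gauges}

\nnpar{General notations.}
Let $Y$ be a complex projective manifold of dimension $n$ with K\"ahler form $\omega$. Disconnected manifolds are treated one component at a time. Let $D$ be an effective divisor and $U=Y\setminus D$. Choose a smooth metric on $\OO(D)$ such that $y=-\log\|s_D\|^2\ge e$, and put $\ell=\log y$. We write $\ddc=\frac{i}{2\pi}\partial\bar\partial$. On $U$, the form $\ddc y$ is the restriction of a smooth form on $Y$. Normal crossing divisors are assumed to have smooth components.

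We write $a\prec b$ if $a\le Ab$ for a constant $A$, and $|\gamma|_\Omega$ for the pointwise norm of a form with respect to a positive $(1,1)$-form $\Omega$. We fix two smooth functions on $[0,\infty)$. The first, $\chi$, has values in $[0,1]$, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The second, $\mu$, is concave and nondecreasing, equals $x$ on $[0,1]$ and is constant on $[2,\infty)$. The functions $\mu_R(x)=R\mu(x/R)$ increase to $x$ as $R\to\infty$.

A $(p,p)$-current is called \emph{exact} if it lies in $\Img\partial+\Img\bar\partial$, and $\equiv$ denotes equality modulo exact currents. By the duality between Aeppli and Bott--Chern cohomology, a current is exact if and only if it vanishes on all smooth closed forms of complementary bidegree. Hence weak limits of exact currents are exact.

\nnpar{Functions of finite energy.}
Let $f\le0$ be $C\omega$-plurisubharmonic on $Y$. It has \emph{finite energy} if the integrals
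\begin{equation}\label{eq:energy}
\int_Y|f_j|\,(2C\omega+\ddc f_j)^n
\end{equation}
stay bounded for one, and then for every, sequence of bounded $C\omega$-plurisubharmonic functions $f_j\le 0$ decreasing to $f$. This is the class $\mathcal E^1$ of \cite{GZ}, and the normalization $f\le 0$ is immaterial. The notion does not depend on $C$ or $\omega$, since the forms in \eqref{eq:energy} change by bounded factors. Integration along the fibres shows that it is preserved by pull-back under a submersion of projective manifolds. We use the following facts from \cite[\S\S1--2]{GZ} and \cite[\S2]{BBGZ}.
\begin{enumerate}[(E1)]
\item The functions of finite energy form a convex cone.
\item A quasi-plurisubharmonic function that is bounded below by a function of finite energy has finite energy.
\item If $f,g$ are $\omega$-plurisubharmonic and of finite energy, then $\int_{\{f<g\}}(\omega+\ddc g)^n\le\int_{\{f<g\}}(\omega+\ddc f)^n$.
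\end{enumerate}

\begin{definition}\label{def:gauge}
A \emph{gauge} $(u,\Omega)$ consists of a smooth proper function $u:U\to[1,\infty)$ and a form $\Omega$ such that, for some $C\ge1$ and $N\ge0$,
\[
\ddc u\le C\ell^N\omega,\qquad \Omega=2C\ell^N\omega-\ddc u ,
\]
subject to one of the following conditions:
\begin{itemize}
\item[(t)] $u\prec y^\alpha$ for some $\alpha<1/2$;
\item[(e)] $N=0$, and the quasi-plurisubharmonic extension of $-u$ to $Y$ has finite energy.
\end{itemize}
We call $u$ a \emph{gauge function} and $\Omega$ a \emph{gauge form}. A family of gauges $(u_j,\Omega_j)$ is \emph{uniform, with bound $u$}, if $C$ and $N$ do not depend on $j$ and $u_j\le u$ for a fixed gauge function $u$.
\end{definition}

From now on one of the cases (t), (e) is fixed. Note that $\Omega\ge\omega$ and $|\ddc u|_\Omega\prec1$. A \emph{morphism} $f:(Y',D')\to(Y,D)$ is a holomorphic map with $f^{-1}(D)\subseteq D'$. In case (e) we also require $f$ to be a submersion.

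\nnpar{The volume of a shell.}

\begin{lemma}\label{lem:shell}
Let $0<\alpha<1$. Let $v$ be smooth on $U$ with $0\le v\le Cy^\alpha$ and $\ddc v\le C\ell^N\omega$, and put $\Omega=2C\ell^N\omega-\ddc v$. Let either $S=1$ and $m=n$, or let $S$ be a smooth closed semipositive $(1,1)$-form on $Y$ and $m=n-1$. Put $\|S\|=\int_Uy\,\omega^m\wedge S$. Then, for $R\ge2$,
\begin{align*}
\int_{R\le y\le2R}\Omega^m\wedge S&\prec(\log R)^{mN}R^{\alpha-1}\|S\|,\\
\int_{R\le y\le2R}dv\wedge\dc v\wedge\Omega^{m-1}\wedge S&\prec(\log R)^{mN}R^{2\alpha-1}\|S\|\qquad(m\ge1),
\end{align*}
with constants independent of $v$, $S$ and $R$.
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth function on $[0,\infty)$ that vanishes on $[2c,\infty)$. Let $T$ be a closed positive $(n-1,n-1)$-form on the compact set $\{y\le4cR\}$. We claim that
\begin{equation}\label{eq:basic}
\int|\ddc\rho(y/R)\wedge T|\prec R^{-1}\int_{y\le4cR}\omega\wedge T .
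\end{equation}
Indeed, $\ddc\rho(y/R)=R^{-2}\rho''dy\wedge\dc y+R^{-1}\rho'\ddc y$, and the second term satisfies the bound. Choose a smooth function $\kappa$ that vanishes on $[3c,\infty)$ and has $\kappa''\ge|\rho''|$. By Stokes' theorem $\int\ddc\kappa(y/R)\wedge T=0$. So $R^{-2}\int\kappa''dy\wedge\dc y\wedge T=-R^{-1}\int\kappa'\ddc y\wedge T$, which bounds the first term.

Assume $\|S\|=1$. Put $c_k=4^{m-k+1}$, $A=2C(\log c_0R)^N$ and $\Theta=A\omega-\ddc v$. The form $\Theta$ is closed, and $\Theta\ge\Omega$ on $\{y\le c_0R\}$. Let $B_k$ and $W_k$ be the integrals of $\Theta^k\wedge\omega^{m-k}\wedge S$ over $\{y\le c_kR\}$ and over $\{R/c_k\le y\le c_kR\}$. Then $B_0\le1$ and $W_0\prec R^{-1}$. For $T=\Theta^{k-1}\wedge\omega^{m-k}\wedge S$, Stokes' theorem gives
\[
\int\rho(y/R)\,\Theta\wedge T=A\int\rho(y/R)\,\omega\wedge T-\int v\,\ddc\rho(y/R)\wedge T .
\]
Take for $\rho$ a cut-off function for $[0,c_k]$, and then one for $[1/c_k,c_k]$. By \eqref{eq:basic},
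\[
B_k\prec AB_{k-1}+R^{\alpha-1}B_{k-1},\qquad W_k\prec AW_{k-1}+R^{\alpha-1}B_{k-1}.
\]
Thus $B_k\prec A^k$ and $W_k\prec A^kR^{\alpha-1}$, which gives the first estimate.

For the second, note that $dv\wedge\dc v\le\frac12\ddc(v^2)+v\Theta$. Multiply by $\rho(y/R)\Theta^{m-1}\wedge S$, where $\rho$ is a cut-off function for $[1,2]$ supported in $[1/2,4]$, and integrate by parts. By \eqref{eq:basic} the result is $\prec R^{2\alpha-1}B_{m-1}+R^\alpha W_m$.
\end{proof}

Apply the lemma to $v=\mu_R(u)$ and sum over dyadic shells. This shows that a gauge of type (t) with $N=0$ is also of type (e). In particular $\ell$ is a gauge function in both cases.

\nnpar{Operations on gauges.}

\begin{lemma}\label{lem:op}
Let $(u,\Omega)$ be a gauge.
\begin{enumerate}[(i)]
\item If $(u',\Omega')$ is another gauge, then $u+u'$ is a gauge function with a gauge form $\ge\Omega+\Omega'$. For $A\ge1$, the pair $(Au,A\Omega)$ is a gauge.
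\item For a morphism $f$ there is a gauge $(u',\Omega')$ on $Y'$ with $f^*u\le u'$ and $f^*\Omega\le\Omega'$. The function $f^*u$ is a difference of gauge functions.
\item If $g$ is smooth on $U$, with $|g|\le Au$ and $\ddc g\ge-A\Omega$, then $v=(A+1)u-g$ is a gauge function. So $g$ is a difference of gauge functions.
\end{enumerate}
For fixed $A$ and $f$, these operations preserve uniform families.
\end{lemma}

\begin{proof}
Part (i) is clear in case (t) and follows from (E1) in case (e). For (ii) take $u'=f^*u+\ell'$. In (iii) we have $u\le v\le(2A+1)u$ and $\ddc v\le(2A+1)C\ell^N\omega$. In case (e) we then apply (E2).
\end{proof}

A family of measures on $U$ is \emph{tight} if their masses outside a compact subset of $U$ can be made uniformly small.

\begin{proposition}\label{prop:tight}
\begin{enumerate}[(i)]
\item If $(u,\Omega)$ is a gauge and $v$ is a gauge function, then $\int_U(u+|dv|_\Omega^2)\,\Omega^n<\infty$.
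\item If $(u_j,\Omega_j)$ is a uniform family with bound $u$, then the measures $u\,\Omega_j^n$ are tight.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove (i) for $v=u$, together with (ii). In case (t), both follow by summing the estimates of lemma \ref{lem:shell} over $R=2^k$, because $2\alpha<1$.

In case (e), the function $w=\mu_R(u)$ is smooth on $Y$, and $\Theta=2C\omega-\ddc w$ is positive. We have
\[
\int dw\wedge\dc w\wedge\Theta^{n-1}=-\int w\,\ddc w\wedge\Theta^{n-1}\le\int w\,\Theta^n ,
\]
and the last integral is bounded in $R$ by \eqref{eq:energy}. On $\{u<R\}$ we have $(w,\Theta)=(u,\Omega)$, so (i) follows for $v=u$. For (ii) we may use the same constant $C$ for $u$ and for the $u_j$. We have
\[
\{u>2s\}\subseteq\{u>u_j/2+s\}\subseteq\{u>s\}.
\]
Apply (E3), with the K\"ahler form $2C\omega$, to $f=-u$ and $g=-u_j/2-s$. This gives $\int_{u>2s}\Omega_j^n\le2^n\int_{u>s}\Omega^n$. Integrating over $s$ we get $\int_{u>2R}u\,\Omega_j^n\le2^{n+1}\int_{u>R}u\,\Omega^n$, which proves (ii).

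For a general $v$, write $v=(u+2v)-(u+v)$. Each of the two gauge functions $w$ on the right has a gauge form $\ge\Omega$. Hence $\int dw\wedge\dc w\wedge\Omega^{n-1}<\infty$ by the case already treated.
\end{proof}

\subsection{Admissible forms}

\begin{definition}\label{def:forms}
A smooth form $\gamma$ on $U$ is \emph{moderate} if $|\gamma|_\Omega\prec1$ for some gauge form $\Omega$. A real $(p,p)$-form $\eta$ on $U$ is \emph{elementary} if
\begin{enumerate}[(i)]
\item $\eta/u$ is moderate for some gauge function $u$, and $\ddc\eta$ is moderate;
\item $d\eta$ is a finite sum of forms $\gamma$, $\partial v\wedge\gamma$ and $\bar\partial v\wedge\gamma$, with $\gamma$ moderate and $v$ a gauge function.
\end{enumerate}
A form on $U$ is \emph{admissible} if it is a finite sum of fibre integrals $\pi_*\eta$, where $\pi:W\to Y$ is a submersion of projective manifolds and $\eta$ is elementary on $(W,\pi^*D)$.

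Elementary forms $\eta_j$ converge \emph{strongly} to an elementary form $\eta$ if they converge in $C^\infty(U)$ and if, for a uniform family $(u_j,\Omega_j)$ with bound $u$, we have $|\eta_j|_{\Omega_j}\prec u$ and $|\ddc\eta_j|_{\Omega_j}\prec1$ uniformly in $j$. Strong convergence of admissible forms is defined term by term, with fixed maps $\pi$.
\end{definition}

By lemma \ref{lem:op}, the moderate forms are an algebra, and moderate and elementary forms are preserved by pull-back. Smooth real $(p,p)$-forms on $Y$ and differences of gauge functions are elementary. So is the product of an elementary form and a closed moderate real $(q,q)$-form.

\nnpar{Integration by parts.}

\begin{proposition}\label{prop:stokes}
Let $\xi,\xi'$ be admissible forms, and let $\sigma$ be a smooth closed real $(q,q)$-form on $Y$.
\begin{enumerate}[(i)]
\item The forms $\xi$ and $\ddc\xi$ are integrable, and their currents satisfy $\ddc[\xi]=[\ddc\xi]$.
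\item The forms $\xi\wedge\sigma$ and $\xi\wedge\ddc\xi'$ are admissible, and $\xi\wedge\ddc\xi'\equiv\xi'\wedge\ddc\xi$.
\item The two products in (ii) preserve strong convergence. Strong convergence implies convergence as currents.
\end{enumerate}
\end{proposition}

\begin{proof}
Passing to fibre products, we may assume that $\xi$ and $\xi'$ are elementary. Choose one gauge $(u,\Omega)$ for all the bounds that occur. Integrability and (iii) follow from proposition \ref{prop:tight}. The same proposition shows that $|d\xi|_\Omega$ is square integrable for $\Omega^n$.

The function $\chi_R=\chi(u/R)$ has compact support in $U$, and
\[
|d\chi_R|_\Omega\prec|du|_\Omega/u,\qquad|\ddc\chi_R|_\Omega\prec1/u+|du|_\Omega^2/u^2 .
\]
So the form $\varepsilon_R=\ddc(\chi_R\xi)-\chi_R\ddc\xi$ is supported in $\{u\ge R\}$ and satisfies
\[
u\,|\varepsilon_R|_\Omega\prec u+|du|_\Omega^2+|d\xi|_\Omega^2 .
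\]
The right side is integrable. Let $\gamma$ be a form of complementary bidegree to $\ddc\xi$, with $|\gamma|_\Omega\prec u$ and $|\ddc\gamma|_\Omega\prec1$. Letting $R\to\infty$ in $\int\chi_R\xi\wedge\ddc\gamma=\int\ddc(\chi_R\xi)\wedge\gamma$, we obtain
\[
\int_U\xi\wedge\ddc\gamma=\int_U\ddc\xi\wedge\gamma .
\]
For $\gamma$ smooth on $Y$ this is (i). For $\gamma=\xi'\wedge\sigma$ it says that $\xi\wedge\ddc\xi'-\xi'\wedge\ddc\xi$ vanishes on all closed forms $\sigma$, which proves (ii).
\end{proof}

\nnpar{Inverse images.}
Currents cannot be pulled back in general, so the next statement needs an argument.

\begin{proposition}\label{prop:pull}
Let $f:(Y',D')\to(Y,D)$ be a morphism and $\xi$ an admissible form. Then $f^*\xi$ is admissible. If $\xi\equiv0$, then $f^*\xi\equiv0$.
\end{proposition}

\begin{proof}
The first claim follows by base change, and the second is clear for submersions. We may therefore assume that we are in case (t), that $Y$ and $Y'$ are connected, and that $n\ge1$. Let $\sigma$ be a smooth closed real form on $Y'$ of complementary bidegree to $f^*\xi$.

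Let $b:Z\to Y'\times Y$ be the blow-up of the graph $\Gamma$ of $f$, with projections $p:Z\to Y'$ and $q:Z\to Y$. Let $G=\operatorname{div}s$ be the exceptional divisor, and let $c$ be the Chern form of a smooth metric on $\OO(G)$. Let $\gamma$ be the $(n-1,n-1)$-component of $q^*c(T_Y,\omega)\,(1+c)^{-1}$. It has integral $1$ on the fibres of $G\to Y'$, and $c\wedge\gamma$ represents $b^*[\Gamma]$ by the key formula \cite[Proposition 6.7]{Fu}. Hence $c\wedge\gamma-b^*\theta$ is the $\ddc$ of a smooth form, where $\theta$ is a smooth closed $(n,n)$-form representing $[\Gamma]$.

The form $\zeta=q^*\xi\wedge p^*\sigma$ is admissible on $(Z,q^*D)$, and $\ddc\zeta=0$. We claim that
\begin{equation}\label{eq:PL}
\int_G\zeta\wedge\gamma=\int_Z\zeta\wedge\gamma\wedge c .
\end{equation}
Granting this, proposition \ref{prop:stokes}(i) gives
\[
\int_{Y'}f^*\xi\wedge\sigma=\int_Z\zeta\wedge b^*\theta=\int_Y\xi\wedge\pr_{2*}(\pr_1^*\sigma\wedge\theta)=0 .
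\]

To prove \eqref{eq:PL}, put $g_\delta=\log(\|s\|^2+\delta)$ and $S_\delta=c+\ddc g_\delta$ for $0<\delta<1$. By proposition \ref{prop:stokes}(i), the right side of \eqref{eq:PL} equals $\int\zeta\wedge\gamma\wedge S_\delta$ for every $\delta$. As $\delta\to0$, the forms $S_\delta$ tend to the current of integration on $G$. The left side of \eqref{eq:PL} converges absolutely, since $\zeta|_G$ is admissible. So it is enough to show that the mass of $\zeta\wedge\gamma\wedge S_\delta$ near $q^{-1}(D)$ is small, uniformly in $\delta$.

Consider one term $\pi_*\eta$ of $\zeta\wedge\gamma$ and work on the source $W$ of $\pi$. For a large constant $A$, all the forms $S=\pi^*S_\delta+A\omega$ are semipositive, and $|\eta\wedge S|\prec u\,\Omega^m\wedge S$ for a fixed gauge. By lemma \ref{lem:shell} it suffices to bound $\|S\|$. Now
\[
\int_Wy\,\omega^m\wedge\ddc\pi^*g_\delta=\int_W\pi^*g_\delta\,\omega^m\wedge\ddc[y],
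\]
and $\ddc[y]$ is a smooth form minus the current of integration on $\pi^*q^*D$. This divisor has no component in common with $\pi^*G$, because $f(Y')\not\subseteq D$. So $\pi^*\log\|s\|^2$ is integrable on it, and the right side stays bounded.
\end{proof}

\nnpar{Log-log forms.}
Suppose that $D$ has normal crossings, with components $D_1,\dots,D_k$. Define $y_i$ and $\ell_i$ using $D_i$. The form $\omega_P=\omega+\sum d\ell_i\wedge\dc\ell_i$ is locally comparable with the Poincar\'e metric. For a log-log form $\eta$ in the sense of \cite[\S1.2]{BKK}, the $\omega_P$-norms of $\eta$, $d\eta$ and $\ddc\eta$ are bounded by powers of $\ell$.

\begin{lemma}\label{lem:loglog}
For each $N\ge0$ there is a gauge of type (t) with $u\succ\ell^{N+1}$ and $\Omega\succ\ell^N\omega_P$. For $N=0$ it is also of type (e). In case (t), every real log-log form of type $(p,p)$ is elementary.
\end{lemma}

\begin{proof}
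Put $L=2Nk+\sum\ell_i$, which is comparable with $\ell$, and $u=L^{N+1}$. Since $dL\wedge\dc L\le k\sum d\ell_i\wedge\dc\ell_i$, we find
\begin{align*}
\frac{-\ddc u}{N+1}&=L^N\sum_i\Big(d\ell_i\wedge\dc\ell_i-\frac{\ddc y_i}{y_i}\Big)-NL^{N-1}dL\wedge\dc L\\
&\ge L^N\Big(\frac12\sum_i d\ell_i\wedge\dc\ell_i-A\omega\Big).
\end{align*}
This gives the gauge. It follows that a form of positive degree is moderate if its $\omega_P$-norm is bounded by a power of $\ell$. The last assertion is now clear.
\end{proof}

\section{Arithmetic Chow rings with admissible forms}\label{sec:chow}

We now enlarge the ring of Gillet and Soul\'e by adding admissible forms to Green currents. Similar push-out constructions, for other classes of currents, occur in \cite{Ma,Ga2}.

\nnpar{Arithmetic Chow groups.}
An \emph{arithmetic variety} $X$ is a regular scheme, flat and quasi-projective over an arithmetic ring, such that $X_\infty$ is projective. The divisor $D\subset X_\infty$ and all metrics on vector bundles over $X$ are taken invariant under the conjugation $F_\infty$. Morphisms must satisfy the conditions of section \ref{sec:forms} on complex points. All Chow groups are tensored with $\mathbb Q$. We use the normalizations of \cite{GS1,GS2}; they are matched with those of \cite{BKK} in \S\S2.4 and 2.6 of that paper.

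We need two facts from \cite[Theorem 1.2.2]{GS1}. A current with smooth $\ddc$ is smooth modulo exact currents. A smooth form that is exact as a current is the sum of $\partial$ and $\bar\partial$ of smooth forms.

Let $T^p$ be the space of admissible $(p,p)$-forms with $F_\infty^*\xi=(-1)^p\xi$, and let $\widetilde T^p$ be its quotient by $\equiv$. By the second fact, $\widetilde T^p$ contains the space $\widetilde A^{p,p}(X_{\mathbb R})$ of \cite{GS1}.

\begin{definition}
We put
\[
\cha^p(X,D)=\big(\cha^p(X)\oplus\widetilde T^{p-1}\big)\big/\big\{(a(\eta),-\eta):\eta\in\widetilde A^{p-1,p-1}(X_{\mathbb R})\big\}.
\]
The class of $(x,\xi)$ is written $x+a(\xi)$. Its cycle class is $\zeta(x)$, and its curvature is $\omega(x+a(\xi))=\omega(x)+\ddc\xi$.
\end{definition}

Let $Z^p$ be the sum of $\ddc T^{p-1}$ and the space of closed forms in $A^{p,p}(X_{\mathbb R})$.

\begin{theorem}\label{thm:ring}
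\begin{enumerate}[(i)]
\item The formula
\[
(x+a(\xi))(x'+a(\xi'))=xx'+a\big(\xi\wedge\omega(x')+\omega(x)\wedge\xi'+\xi\wedge\ddc\xi'\big)
\]
makes $\cha^*(X,D)$ a commutative associative graded ring, contravariant in $(X,D)$. The maps $\zeta$ and $\omega$ are multiplicative. If $X$ is projective over $\mathbb Z$, the arithmetic degree extends by $\widehat{\deg}\,a(\xi)=\frac12\int\xi$.
\item The ring $\cha^*(X)$ is the subring of elements with smooth curvature.
\item There are exact sequences
\begin{gather*}
\CH^{p-1,p}(X)\to\widetilde T^{p-1}\to\cha^p(X,D)\to\CH^p(X)\to0,\\
\begin{aligned}
\CH^{p-1,p}(X)\to H^{p-1,p-1}(X_{\mathbb R})&\to\cha^p(X,D)\\
&\to\CH^p(X)\oplus Z^p\to H^{p,p}(X_{\mathbb R})\to0 .
\end{aligned}
\end{gather*}
\item In case (t), if $D$ has normal crossings, then $\cha^*(X,\Dll)$ is the subring of elements whose curvature is a log-log form.
\end{enumerate}
\end{theorem}

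\begin{proof}
(i) The right side is symmetric by proposition \ref{prop:stokes}(ii). If $\xi'\equiv0$, then $\ddc\xi'=0$ and $\omega(x)\wedge\xi'\equiv0$. If $(x',\xi')=(a(\eta),-\eta)$ with $\eta$ smooth, the right side vanishes, since $x\,a(\eta)=a(\omega(x)\wedge\eta)$. So the product is well defined. Associativity and the multiplicativity of $\zeta$ and $\omega$ follow by expanding the formula. Inverse images are well defined by proposition \ref{prop:pull}.

(ii) The map from $\cha^p(X)$ is injective because $\widetilde A^{p-1,p-1}(X_{\mathbb R})\to\widetilde T^{p-1}$ is. If $x+a(\xi)$ has smooth curvature, then $\ddc[\xi]$ is smooth, so $\xi$ is equivalent to a smooth form.

(iii) Both sequences are exact for smooth forms \cite[Theorem 3.3.5]{GS1}. The first is the push-out of its smooth version. In the second, the kernel of $(\zeta,\omega)$ is unchanged by (ii). The cokernel is unchanged because $(0,\ddc\xi)$ is the image of $a(\xi)$, and has trivial cohomology class by proposition \ref{prop:stokes}(i).

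(iv) By the exact sequences of \cite[\S2.4]{BKK}, the group $\cha^p(X,\Dll)$ is the analogous push-out, formed with log-log forms modulo $\partial$ and $\bar\partial$ of log-log forms. Its product is given by the same formula. Log-log forms have no residues \cite[\S1.2]{BKK}, so lemma \ref{lem:loglog} yields a ring homomorphism to $\cha^*(X,D)$.

The Poincar\'e lemma of \cite[\S\S1.3, 2.2]{BKK} says that the Deligne complexes of smooth forms and of log-log forms are quasi-isomorphic. Thus a $\ddc$-closed log-log form is smooth modulo $\partial$ and $\bar\partial$ of log-log forms, and this gives injectivity. It also follows that a closed log-log form is smooth modulo $\ddc$ of a log-log form. So an element with log-log curvature has smooth curvature after subtracting $a(\eta)$ for some log-log form $\eta$, and we conclude by (ii).
\end{proof}

\section{Bott--Chern forms of admissible hermitian vector bundles}\label{sec:bc}

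We return to a complex pair $(Y,D)$. After checking the stability properties of our metrics, we approximate them by smooth ones and study their Bott--Chern forms.

\subsection{Admissible metrics}

Let $E$ be a vector bundle of rank $r$ on $Y$ with a smooth metric $h_0$. For a metric $h$ on $E|_U$, let $K(h)$ be $\frac{i}{2\pi}$ times its Chern curvature. We write $K(h)\le\Omega$ if $h(K(h)e,e)\le h(e,e)\,\Omega$ for all vectors $e$. This inequality passes to subbundles. Recall that $K(e^{-f}h)=K(h)+\ddc f$.

\begin{definition}\label{def:metric}
A smooth metric $h$ on $E|_U$ is \emph{admissible} if there is a gauge $(u,\Omega)$ such that
\[
e^{-u}h_0\le h\le e^uh_0,\qquad K(h)\le\Omega .
\]
We say \emph{tame} in case (t) and \emph{of finite energy} in case (e). A family of metrics is \emph{uniform} if its gauges can be chosen to form a uniform family. A uniform sequence converges \emph{strongly} to an admissible metric if it converges to it in $C^\infty(U)$.
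\end{definition}

These notions do not depend on $h_0$.

\begin{proposition}\label{prop:metric}
\begin{enumerate}[(i)]
\item If $h$ is admissible, then the norm of $K(h)$ with respect to $h$ and a suitable gauge form is bounded. In definition \ref{def:metric} one may replace $K(h)\le\Omega$ by $K(h)\ge-\Omega$.
\item Admissibility is preserved by duals, direct sums, tensor products, subbundles, quotient bundles and pull-back under morphisms.
\item Statements (i) and (ii) hold uniformly in uniform families.
\item If $D$ has normal crossings, then log-singular metrics and good metrics are tame.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $g=\log(\det h/\det h_0)$. Then $|g|\le ru$ and $\ddc g=c_1(E,h_0)-\tr K(h)\ge-A\Omega$. By lemma \ref{lem:op}(iii), $g$ is a difference of gauge functions, so $\tr K(h)$ is moderate. We have
\[
\tr K(h)-(r-1)\Omega\le K(h)\le\Omega ,
\]
and polarization bounds the norm of $K(h)$. In particular the dual metric is admissible. Applying this to the dual gives the second claim of (i).

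Direct sums, tensor products, subbundles and pull-backs are immediate from lemma \ref{lem:op}, and quotients follow by duality. No constant in these arguments depends on anything but $C$, $N$ and the smooth data, whence (iii).

Let $h$ be log-singular or good. Then $y^{-A}h_0\le h\le y^Ah_0$ for some $A$. In a local holomorphic frame, the entries of $K(h)$ have $\omega_P$-norm $\prec\ell^N$ for some $N$. For a tangent vector $w$, the endomorphism $-iK(h)(w,\bar w)$ is self-adjoint for $h$. Its $h$-norm therefore equals its spectral radius, which can be estimated in any frame. Thus $K(h)\le A\ell^N\omega_P$, and (iv) follows from lemma \ref{lem:loglog}.
\end{proof}

\nnpar{Approximation by smooth metrics.}

\begin{lemma}\label{lem:approx}
Every admissible metric is the strong limit of metrics that are smooth on $Y$. If it is invariant under $F_\infty$, they can be chosen invariant.
\end{lemma}

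\begin{proof}
Let $(u,\Omega)$ be a gauge for $h$. In the invariant case replace $u$ by $u+F_\infty^*u$. The metric $g=e^{-2u}h$ satisfies $g\le e^{-u}h_0$ and $K(g)\le3\Omega$. For $R\ge1$ put $\chi_R=\chi(u/R)$ and
\[
g_R=\chi_R^2\,g+e^{-R/2}h_0,\qquad h_R=e^{2\mu_R(u)}g_R .
\]
On $\{u\ge2R\}$ the metric $h_R$ is a constant multiple of $h_0$, so it is smooth on $Y$. On $\{u\le R\}$ it equals $h+e^{2u-R/2}h_0$, so $h_R\to h$ in $C^\infty(U)$. Moreover $e^{-u}h_0\le h_R\le2e^{2u}h_0$.

Where $\chi_R>0$, the metric $g_R$ is induced by the diagonal embedding of $E$ in $(E,\chi_R^2g)\oplus(E,e^{-R/2}h_0)$. Hence
\[
g_R(K(g_R)e,e)\le A\,g_R(e,e)\,\Omega+2g(e,e)\big(d\chi_R\wedge\dc\chi_R-\chi_R\ddc\chi_R\big).
\]
This is clear in the interior of $\{\chi_R=0\}$, so by continuity it holds on all of $U$. The last term is supported in $\{R\le u\le2R\}$. On this set $g\le e^{-R/2}g_R\prec u^{-2}g_R$. Therefore
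\[
K(h_R)\le A'\big(\Omega+u^{-2}du\wedge\dc u\big)-2\ddc\mu_R(u),
\]
with $A'$ independent of $R$. Finally $u^{-2}du\wedge\dc u\le C\ell^N\omega-\ddc\log u$. So, for a large constant $A''$, the functions $A''(u+\log u+\mu_R(u))$ define a uniform family of gauges for the metrics $h_R$.
\end{proof}

\subsection{Bott--Chern forms}

\nnpar{Change of metrics.}
Let $\phi$ be a symmetric power series in $r$ variables with rational coefficients, and let $\phi(h)=\phi(K(h))$ be the Chern form. Let $t$ be the coordinate of $\PP^1$. On the pull-back of $E$ to $U\times\PP^1$ consider the metric
\[
\widetilde h=\frac{h_0+|t|^2h}{1+|t|^2}.
\]
It is induced by an embedding in $(E,h_0)(1)\oplus(E,h)(1)$, so it is admissible if $h$ is. The \emph{Bott--Chern form} used in \cite[\S3.2]{BKK} is, in our normalization,
\[
\phi(h_0,h)=-\int_{\PP^1}\phi(\widetilde h)\log|t|^2 .
\]
For a smooth form $\eta$ on $Y\times\PP^1$, the Poincar\'e--Lelong formula gives
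\begin{equation}\label{eq:homotopy}
\eta|_{t=\infty}-\eta|_{t=0}\equiv-\int_{\PP^1}\ddc\eta\,\log|t|^2 .
\end{equation}

\begin{theorem}\label{thm:bc}
Let $h$ be admissible.
\begin{enumerate}[(i)]
\item There is an admissible form $\xi_\phi(h_0,h)$ with $\ddc\xi_\phi(h_0,h)=\phi(h)-\phi(h_0)$. It commutes with pull-back, vanishes for $h=h_0$, and converges strongly when $h$ does.
\item The form $\phi(h_0,h)$ is integrable, and $\phi(h_0,h)\equiv\xi_\phi(h_0,h)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $\pi:P\to Y$ be the bundle of lines in $E$, and let $\theta_h$ be the Chern form of $\OO(1)$ for the metric induced by $h$. The Segre forms, defined by $s(h)c(h)=1$, satisfy $s_k(h)=\pi_*\theta_h^{r-1+k}$ pointwise (\cite{Mou}, \cite[Proposition 2.1]{Di}).

The function $g=\log(h(e,e)/h_0(e,e))$ on $\pi^{-1}(U)$ satisfies $|g|\le\pi^*u$ and $\ddc g=\theta_h-\theta_{h_0}$. As $\OO(-1)$ is a subbundle of $\pi^*E$, we have $\theta_h\ge-\pi^*\Omega$. By lemma \ref{lem:op}, $g$ is a difference of gauge functions, and $\theta_h$ is moderate. This holds uniformly in uniform families. So
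\[
\xi_{s_k}(h_0,h)=\pi_*\Big(g\sum_{i+j=r-2+k}\theta_h^i\wedge\theta_{h_0}^j\Big)
\]
has the required properties. The symmetric polynomials $s_1,\dots,s_r$ generate the ring of symmetric polynomials freely. We extend the definition to ordered monomials by the rule
\[
\xi_{\phi\psi}=\xi_\phi\wedge\psi(h)+\phi(h_0)\wedge\xi_\psi ,
\]
and then by linearity. The properties are preserved, by proposition \ref{prop:stokes}.

(ii) If $h$ is smooth, apply \eqref{eq:homotopy} to $\xi_\phi(h_0,\widetilde h)$. In general, let smooth metrics $h_j$ converge strongly to $h$, and include $h$ itself in this uniform family. Let $u$ be a bound for the family, let $\sigma$ be a smooth form on $Y$, and put $\tau=\log|t|^2$. We show that the direct images on $U$ of the measures
\begin{equation}\label{eq:meas}
|\tau\,\phi(\widetilde h_j)\wedge\sigma|
\end{equation}
are tight. It then follows that $\phi(h_0,h)$ is integrable and is the weak limit of the $\phi(h_0,h_j)$, so that (ii) results from (i).

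The $\widetilde h_j$ form a uniform family on $Y\times\PP^1$, with a multiple of $u$ as a bound. So on $\{|\tau|\le2u\}$ the measure \eqref{eq:meas} is $\prec u\,\widetilde\Omega_j^{n+1}$, for a uniform family of gauge forms $\widetilde\Omega_j$. Proposition \ref{prop:tight}(ii) applies to this part.

The restrictions $h_{j,t}$ of $\widetilde h_j$ to $Y\times\{t\}$ form a uniform family on $Y$. Choose a uniform family of gauge forms $\Omega_{j,t}$ that bound $K(h_j)$ and $K(h_{j,t})$. Up to the factor $1+|t|^2$, the metric $\widetilde h_j$ is that of the subbundle $\{(e,te)\}$ of $(E,h_0)\oplus(E,h_j)$. We estimate its second fundamental form. In the directions of $Y$ it is bounded with respect to $\Omega_{j,t}$, by the Gauss equation. In the direction $t\,\partial/\partial t$ it sends $(e,te)$ to the class of $(0,te)$, which is also the class of $(-e,0)$. Its squared norm in this direction is thus at most $e^{u-|\tau|}$. The factor $1+|t|^2$ contributes a curvature $\prec e^{-|\tau|}d\tau\wedge\dc\tau$.

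Hence, on $\{|\tau|>2u\}$, the curvature $K(\widetilde h_j)$ is uniformly bounded with respect to $\Omega_{j,t}+e^{-|\tau|/2}d\tau\wedge\dc\tau$. On this set the measure \eqref{eq:meas} is
\[
\prec|\tau|e^{-|\tau|/2}\,\Omega_{j,t}^n\wedge d\tau\wedge\dc\tau .
\]
We apply proposition \ref{prop:tight}(ii) to the family $\Omega_{j,t}$ and integrate over $t$.
\end{proof}

We denote the common class of the two forms by $\widetilde\phi(h_0,h)$. For a second smooth metric $h_0'$ we have
\begin{equation}\label{eq:cocycle}
\widetilde\phi(h_0,h)=\widetilde\phi(h_0,h_0')+\widetilde\phi(h_0',h).
\end{equation}
This is known for smooth $h$ \cite[\S1]{GS2}, and it passes to the limit by lemma \ref{lem:approx}. For two admissible metrics we can therefore put $\widetilde\phi(h,h')=\widetilde\phi(h_0,h')-\widetilde\phi(h_0,h)$.

\nnpar{Exact sequences.}
Let $\mathcal E:0\to S\to E\to Q\to0$ be exact on $Y$. Let $h$ be an admissible metric on $E$, and let $h_S$, $h_Q$ be the induced metrics. Let $J$ be the orthogonal projection onto $S$, and let $K_{ij}$ be the blocks of $K(h)$. Put
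\[
K_s=\begin{pmatrix}(1-s)K(h_S)+sK_{11}&K_{12}\\ sK_{21}&(1-s)K(h_Q)+sK_{22}\end{pmatrix},
\quad
\Phi(s)=\frac{d}{d\lambda}\Big|_{\lambda=0}\phi(K_s+\lambda J).
\]
By the formula of Bott and Chern (\cite{BC}, see \cite[\S1]{Mou}), the form
\begin{equation}\label{eq:seq}
\phi(\mathcal E,h)=\int_0^1\frac{\Phi(s)-\Phi(0)}{s}\,ds
\end{equation}
satisfies $\ddc\phi(\mathcal E,h)=\phi(h_S\oplus h_Q)-\phi(h)$, and it represents the Bott--Chern class of $\mathcal E$ when $h$ is smooth.

\begin{lemma}\label{lem:seq}
The form $\phi(\mathcal E,h)$ is elementary, and it converges strongly when $h$ does.
\end{lemma}

\begin{proof}
By proposition \ref{prop:metric}, the curvatures of $h$, $h_S$ and $h_Q$ are bounded with respect to a gauge form, uniformly in uniform families. By the Gauss equation, so is the second fundamental form $\beta$. The matrix $K_s$ is the curvature of the connection $\nabla_s=\nabla+(s-1)\beta$. By the Bianchi identity, $d\Phi(s)$ is obtained from $\Phi(s)$ by replacing $J$ with $\nabla_sJ$, which is linear in $\beta$ and $\beta^*$. Everything is polynomial in $s$. So the form \eqref{eq:seq}, its differential and its $\ddc$ are all moderate.
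\end{proof}

If $S$ and $Q$ carry arbitrary admissible metrics $h'$ and $h''$, we define $\widetilde\phi(\overline{\mathcal E})$ as the sum of the class of $\phi(\mathcal E,h)$ and $\widetilde\phi(h_S\oplus h_Q,h'\oplus h'')$.

\section{Characteristic classes and $K$-theory of admissible hermitian vector bundles}\label{sec:classes}

We can now define the arithmetic classes. Afterwards we show that the hypotheses on the metric cannot be weakened.

\subsection{Arithmetic Chern classes}

\nnpar{The main theorem.}
Let $(X,D)$ be as in section \ref{sec:chow}. We write $\widehat\phi_{\mathrm{GS}}$ for the classes of \cite{GS2}.

\begin{theorem}\label{thm:main}
Let $\overline E=(E,h)$ be a vector bundle on $X$ with an admissible metric. The class
\[
\widehat\phi(\overline E)=\widehat\phi_{\mathrm{GS}}(E,h_0)+a\big(\widetilde\phi(h_0,h)\big)\in\cha^*(X,D)
\]
does not depend on the smooth metric $h_0$. It has the following properties.
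\begin{enumerate}[(1)]
\item \emph{Functoriality.} For every morphism $f$ we have $f^*\widehat\phi(\overline E)=\widehat\phi(f^*\overline E)$.
\item \emph{Chern forms.} We have $\omega(\widehat\phi(\overline E))=\phi(h)$ and $\zeta(\widehat\phi(\overline E))=\phi(E)$.
\item \emph{Universal identities.} The map $\phi\mapsto\widehat\phi(\overline E)$ is a ring homomorphism, and $\widehat{\ch}$ is additive on orthogonal sums and multiplicative on tensor products. If $\phi(T_1+T,\dots,T_r+T)=\sum_i\phi_i(T_1,\dots,T_r)T^i$, then for admissible line bundles
\begin{align*}
\widehat\phi(\overline L_1\oplus\dots\oplus\overline L_r)&=\phi\big(\widehat c_1(\overline L_1),\dots,\widehat c_1(\overline L_r)\big),\\
\widehat\phi(\overline E\otimes\overline L)&=\sum_i\widehat\phi_i(\overline E)\,\widehat c_1(\overline L)^i .
\end{align*}
\item \emph{Exact sequences.} For a short exact sequence $\overline{\mathcal E}$ with arbitrary admissible metrics, $\widehat\phi(\overline S\oplus\overline Q)-\widehat\phi(\overline E)=a(\widetilde\phi(\overline{\mathcal E}))$.
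\item \emph{Change of metrics and continuity.} We have $\widehat\phi(E,h')-\widehat\phi(E,h)=a(\widetilde\phi(h,h'))$. If $h_j\to h$ strongly, then $\widetilde\phi(h,h_j)\to0$. For $X$ projective over $\mathbb Z$, all mixed arithmetic Chern numbers are continuous under strong convergence.
\item \emph{Comparison.} For smooth $h$ the class is $\widehat\phi_{\mathrm{GS}}(E,h)$. In case (t), for log-singular $h$, it is the class of \cite[Theorem 4.1]{BKK}.
\end{enumerate}
In case (t), the classes are determined by (1), (2) and their values for smooth metrics.
\end{theorem}

\begin{proof}
The class lies in $\cha^*(X,D)$ by theorem \ref{thm:bc}, and it is independent of $h_0$ by \eqref{eq:cocycle}. Properties (1), (2) and (5) follow from theorem \ref{thm:bc}(i) and proposition \ref{prop:stokes}(iii). The class of \cite{BKK} is defined by the same formula, with the form $\phi(h_0,h)$. So (6) follows from theorems \ref{thm:bc}(ii) and \ref{thm:ring}(iv).

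We prove (3) and (4) together. By (5), we may assume in (4) that the metrics on $S$ and $Q$ are induced. Let $\mathbf h$ be the tuple of metrics that enter one of the identities, and let $\mathbf h_0$ be a tuple of smooth metrics on the same bundles. Let $\Delta(\mathbf h)$ be the difference of the two sides. By \cite[\S4]{GS2}, it vanishes for smooth metrics on every arithmetic variety.

Expand $\Delta(\mathbf h)-\Delta(\mathbf h_0)$ with the product formula of theorem \ref{thm:ring}. We obtain $\Delta(\mathbf h)=a(\xi(\mathbf h))$ for an explicit admissible form $\xi(\mathbf h)$. Each of its terms is a product of Chern forms with one form $\xi_\psi$, or is the difference $\phi(\mathcal E,h_0)-\phi(\mathcal E,h)$. So $\xi$ commutes with pull-back, vanishes at $\mathbf h_0$, and preserves strong convergence.

If $\mathbf h$ is smooth, then $\ddc\xi(\widetilde{\mathbf h})=\omega(\Delta(\widetilde{\mathbf h}))=0$ on $X_\infty\times\PP^1$, and \eqref{eq:homotopy} shows that $\xi(\mathbf h)$ is exact. By lemma \ref{lem:approx}, for admissible $\mathbf h$ the current $\xi(\mathbf h)$ is a limit of exact currents. Hence it is exact, and $\Delta(\mathbf h)=0$.

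For uniqueness, let $\widehat\phi'$ be a second theory. On $X\times\PP^1$ the element $\delta=\widehat\phi'(E,\widetilde h)-\widehat\phi(E,\widetilde h)$ has curvature zero. By theorem \ref{thm:ring}(ii) it lies in $\cha^*(X\times\PP^1)$. A class of curvature zero in this group has the same restriction to $t=0$ and to $t=\infty$ \cite[Theorem 4.4.6]{GS1}. The first restriction vanishes, and the second is $\widehat\phi'(\overline E)-\widehat\phi(\overline E)$.
\end{proof}

\nnpar{Arithmetic $K$-theory.}
Let $\widehat K_0(X,D)$ be generated by the pairs $(\overline E,\xi)$, with $\overline E$ admissible and $\xi\in\bigoplus_p\widetilde T^p$. The relations are $(\overline S,\xi')+(\overline Q,\xi'')=(\overline E,\xi'+\xi''+\widetilde{\ch}(\overline{\mathcal E}))$.

\begin{corollary}
The map $(\overline E,\xi)\mapsto\widehat{\ch}(\overline E)+a(\xi)$ is an isomorphism from $\widehat K_0(X,D)\otimes\mathbb Q$ to $\cha^*(X,D)$.
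\end{corollary}

\begin{proof}
The map is well defined by property (4). Let $P$ be the push-out of $\widehat K_0(X)\otimes\mathbb Q$ along $\bigoplus\widetilde A^{p,p}(X_{\mathbb R})\to\bigoplus\widetilde T^p$. Changing metrics shows that $P$ surjects onto $\widehat K_0(X,D)\otimes\mathbb Q$. The composite $P\to\cha^*(X,D)$ is bijective, because $\widehat{\ch}$ is a rational isomorphism for smooth metrics \cite[Theorem 7.3.4]{GS2}.
\end{proof}

\subsection{Optimality}

In proposition \ref{prop:sharp} and example \ref{ex:half}, $X$ is projective over $\mathbb Z$ of relative dimension $n\ge1$.

\nnpar{Finite energy is necessary.}
A smooth metric $h$ on $E|_U$ is \emph{quasi-positive} if $K(h)\ge-A\omega$ and $h\ge A^{-1}h_0$ for some $A>0$. Write $\det h=e^{-f}\det h_0$. Then $f$ is bounded above, and it extends to a quasi-plurisubharmonic function on $X_\infty$. Choose a smooth hermitian line bundle $\overline L$ such that $\omega_1=c_1(\overline L)+c_1(E,h_0)$ is a K\"ahler form and $f$ is $\omega_1$-plurisubharmonic. By \cite{BlK} there are smooth $\omega_1$-plurisubharmonic functions $f_j$ decreasing to $f$. After averaging they are invariant under $F_\infty$.

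\begin{proposition}\label{prop:sharp}
For a quasi-positive metric $h$ the following are equivalent:
\begin{enumerate}[(i)]
\item the metric $h$ has finite energy;
\item the function $f$ has finite energy;
\item the numbers $\widehat{\deg}\big(\widehat c_1(\overline L)+\widehat c_1(\det E,e^{-f_j}\det h_0)\big)^{n+1}$ do not tend to $-\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
If (i) holds, then $f\ge-ru$, and (E2) gives (ii). Assume (ii). The eigenvalues of $h$ with respect to $h_0$ are bounded below and have product $e^{-f}$, so they are $\prec e^{-f}$. For large $A$, the function $u=A(\ell+\sup f-f)$ is thus a gauge function with $e^{-u}h_0\le h\le e^uh_0$ and $K(h)\ge-\Omega$. Proposition \ref{prop:metric}(i) gives (i).

Up to an additive constant, the number in (iii) equals
\[
\frac12\sum_{k=0}^n\int f_j\,(\omega_1+\ddc f_j)^k\wedge\omega_1^{n-k}.
\]
We may assume $f_j\le0$. Then the negative of this sum is comparable with \eqref{eq:energy}, by the binomial formula. So (ii) and (iii) are equivalent.
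\end{proof}

Thus the convergence of one number, which involves only the determinant, already guarantees that all arithmetic characteristic classes exist.

\nnpar{The exponent and the curvature bound.}

\begin{example}\label{ex:half}
Let $D\ne\emptyset$, let $\omega=c_1(\overline L)$, and give $\OO_X$ the metric $e^{-f}$, where $f=y^{1/2}$ or $f=\sin y$. The first metric satisfies \eqref{eq:intro} with $u=y^{1/2}$. The second is bounded above and below. In both cases $\int_Udf\wedge\dc f\wedge\omega^{n-1}=\infty$, because $\int^\infty f'(y)^2dy=\infty$. Let $f_j$ be any smooth invariant functions that tend to $f$ in $C^\infty(U)$. By Fatou's lemma,
\[
\widehat{\deg}\big(\widehat c_1(\OO_X,e^{-f_j})^2\,\widehat c_1(\overline L)^{n-1}\big)=-\frac12\int df_j\wedge\dc f_j\wedge\omega^{n-1}\longrightarrow-\infty .
\]
\end{example}

\nnpar{Extensions.}

\begin{example}\label{ex:ext}
Let $Y=M\times\PP^1$, where $M$ is a curve of positive genus. Let $D=M\times\{0\}$, with $y$ pulled back from $\PP^1$. Let $0\to\OO\to E\to\OO\to0$ be the pull-back of a non-split extension on $M$. Give the subbundle the metric $y^2$ and the quotient the metric $1$. Both are log-singular and good. We claim that no metric $h$ on $E|_U$ that induces them has an integrable form $\ch_2(h)$.

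By \eqref{eq:seq} we have $\ch_2(h)=-\ddc b$, where $b=K_{11}-K(h_S)=\frac{i}{2\pi}y^2\,\bar\gamma\wedge\gamma$. Here $\gamma$ is $\bar\partial$ of the orthogonal lift of $1$. On each curve $M\times\{z\}$ the form $\gamma$ represents the same non-zero class in $H^1(M,\OO)$. Hence $F(z)=\int_{M\times\{z\}}b\succ y^2$. If $\ch_2(h)$ were integrable, then $\ddc F$ would have finite mass on a punctured disc around $0$. The means of $F$ over circles would then be $\prec y$, a contradiction.
\end{example}

\section{Hodge bundles and automorphic vector bundles}\label{sec:hodge}

In this section $D$ has normal crossings. Both families of examples are pulled back from homogeneous spaces, and one argument covers them.

\nnpar{Homogeneous bundles.}
Let a Lie group $G$ act transitively and holomorphically on a complex manifold $M$, preserving a hermitian metric. Let $\Phi$ be a holomorphic map from the universal cover of $U$ to $M$, equivariant for a homomorphism $\pi_1(U)\to G$. Near a point of $D$, the set $U$ has the form $(\Delta^*)^k\times\Delta^{n-k}$. It is covered by $\mathbb H^k\times\Delta^{n-k}$, with $z_i=e^{2\pi\sqrt{-1}\,x_i}$ for $i\le k$. We assume that on these local covers $\Phi$ is Lipschitz for the Poincar\'e metric.

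\begin{lemma}\label{lem:homog}
Let $(E,h)$ be the hermitian bundle on $U$ obtained from a $G$-equivariant holomorphic bundle on $M$ with an invariant metric.
\begin{enumerate}[(i)]
\item The curvature $K(h)$ is bounded with respect to $h$ and $\omega_P$, and the Chern forms of $h$ are log-log forms.
\item Suppose that the bundle on $M$ is $M\times V$, for a representation $V$ of $G$, and that the local monodromies on $V$ are unipotent. Then $y^{-A}h_0\le h\le y^Ah_0$ for some $A$, where $h_0$ is a smooth metric on Deligne's canonical extension.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The curvature on $M$ is invariant, hence bounded, and $\Phi$ is Lipschitz. This gives the first claim.

Let $x$ be a point with $\Img x_i\ge1$ for $i\le k$ and $|x_i|\le1/2$ for $i>k$. For small $w\in\mathbb C^n$, let $\iota_x(w)$ have coordinates $x_i+w_i\Img x_i$ for $i\le k$ and $x_i+w_i$ for $i>k$. Fix $o\in M$, and choose $g_x\in G$ with $g_x\Phi(x)=o$. The maps $g_x\circ\Phi\circ\iota_x$ are holomorphic and uniformly Lipschitz. So they send a fixed ball into a fixed bounded chart around $o$. By Cauchy's estimates, each of their derivatives at $0$ is bounded independently of $x$.

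Now let $\gamma$ be an invariant form on $M$. Write $\Phi^*\gamma$ in terms of the forms $dx_i/\Img x_i$ for $i\le k$, the forms $dx_i$ for $i>k$, and their conjugates. By the above, the coefficients and all their derivatives in $x$ and $\bar x$ are bounded. Since $\partial/\partial x_i$ is a constant multiple of $z_i\,\partial/\partial z_i$ for $i\le k$, the form has Poincar\'e growth of infinite order in the sense of \cite[\S1.5]{BKK}. Chern forms are closed and their components have pure type, so they are log-log.

(ii) By homogeneity, $d\log h(e,e)$ is bounded on $M$, uniformly in $0\ne e\in V$. A point $x$ as above with $0\le\operatorname{Re}x_i\le1$ for $i\le k$ lies at distance $\prec1+\sum_{i\le k}\log\Img x_i$ from a base point. So in a flat frame $h$ and $h^{-1}$ are bounded by a power of $y$. A frame of the canonical extension differs from a flat frame by $\exp(\sum x_iN_i)$, with commuting nilpotent $N_i$. This matrix and its inverse are polynomial in $x$.
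\end{proof}

\nnpar{The two families.}
We consider the following bundles.

\emph{Hodge bundles.} Take a polarized real variation of Hodge structure on $U$ with unipotent local monodromies. By the nilpotent orbit theorem \cite{Sch,CKS}, the Hodge filtration extends to a filtration $F^\bullet$ of Deligne's extension by subbundles. We give $F^p/F^q$ the Hodge metric.

\emph{Automorphic bundles.} Let $U=\Gamma\backslash B$, where $B=G/K$ is a bounded symmetric domain and $\Gamma$ is a neat arithmetic group. Let $Y$ be a smooth projective toroidal compactification. Any $G_{\mathbb C}$-equivariant bundle $\check E$ on the compact dual defines a bundle on $U$, and we give it any $G$-invariant metric. It has a canonical extension to $Y$. The canonical extension is an exact tensor functor, which agrees with Mumford's extension on fully decomposed bundles and with Deligne's on flat ones \cite[\S4]{Ha}.

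\begin{theorem}\label{thm:hodge}
Let $\overline E$ be a hermitian vector bundle on $(X,D)$ which, on each component of $X_\infty$, is a Hodge bundle or the canonical extension of an automorphic bundle. Then its metric is tame and of finite energy, and
\[
\widehat\phi(\overline E)\in\cha^*(X,\Dll)
\]
for every $\phi$. All subbundles and quotient bundles of tensor constructions on such bundles are also tame and of finite energy.
\end{theorem}

\begin{proof}
The period map is Lipschitz because it is horizontal \cite[\S3]{Sch}. A holomorphic map to $B$ is Lipschitz by the Schwarz lemma. So lemma \ref{lem:homog} applies in both cases.

We check that $y^{-A}h_0\le h\le y^Ah_0$. For Hodge bundles this follows from lemma \ref{lem:homog}(ii) by passing to subquotients. In the automorphic case, let $\check L$ be a power of the anticanonical bundle such that $\check E\otimes\check L$ is globally generated, and let $V$ be its space of sections. Then $\check E$ is an equivariant quotient of $V\otimes\check L^{-1}$, and the same holds for the canonical extensions. The local monodromies are unipotent since $\Gamma$ is neat. The bound holds for $V$ by lemma \ref{lem:homog}(ii), and for the line bundle by \cite[Theorem 3.1]{Mu}. Hence it holds for the quotient metric. Any two invariant metrics are bounded by constant multiples of each other, so it holds for $h$.

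By lemma \ref{lem:homog}(i), a multiple of the gauge of lemma \ref{lem:loglog} with $N=0$ is now a gauge for $h$. It is of both types. The curvature of $\widehat\phi(\overline E)$ is a log-log form, so the class lies in $\cha^*(X,\Dll)$ by theorem \ref{thm:ring}(iv). The last assertion is proposition \ref{prop:metric}(ii).
\end{proof}

Theorem \ref{thm:intro} is the combination of proposition \ref{prop:metric}, theorems \ref{thm:ring} and \ref{thm:main}, proposition \ref{prop:sharp}, example \ref{ex:half} and theorem \ref{thm:hodge}.

\begin{thebibliography}{99}

\bibitem{BBGZ} R.~Berman, S.~Boucksom, V.~Guedj, A.~Zeriahi, \emph{A variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).

\bibitem{BF} R.~Berman, G.~Freixas i Montplet, \emph{An arithmetic Hilbert--Samuel theorem for singular hermitian line bundles and cusp forms}, Compos. Math. 150 (2014).

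\bibitem{BlK} Z.~B{\l}ocki, S.~Ko{\l}odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem{Bo} J.-B.~Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).

\bibitem{BC} R.~Bott, S.~S.~Chern, \emph{Hermitian vector bundles and the equidistribution of the zeroes of their holomorphic sections}, Acta Math. 114 (1965).

\bibitem{BK} J.~I.~Burgos Gil, J.~Kramer, \emph{On the height of the universal abelian variety}, arXiv:2403.11745.

\bibitem{BKK} J.~I.~Burgos Gil, J.~Kramer, U.~K\"uhn, \emph{Arithmetic characteristic classes of automorphic vector bundles}, Doc. Math. 10 (2005). Cited with the numbering of arXiv:math/0502085.

\bibitem{CG} Y.~Cai, W.~Gubler, \emph{Abstract divisorial spaces and arithmetic intersection numbers}, arXiv:2409.00611.

\bibitem{CKS} E.~Cattani, A.~Kaplan, W.~Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).

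\bibitem{Di} S.~Diverio, \emph{Segre forms and Kobayashi--L\"ubke inequality}, Math. Z. 283 (2016); arXiv:1503.02512.

\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{Ga1} J.~Gao, \emph{Characteristic classes of adelic vector bundles and applications}, arXiv:2609.12138.

\bibitem{Ga2} J.~Gao, \emph{Adelic intersection theory}, arXiv:2612.24895.

\bibitem{GS1} H.~Gillet, C.~Soul\'e, \emph{Arithmetic intersection theory}, Publ. Math. IH\'ES 72 (1990).

\bibitem{GS2} H.~Gillet, C.~Soul\'e, \emph{Characteristic classes for algebraic vector bundles with Hermitian metric I, II}, Ann. of Math. 131 (1990).

\bibitem{GZ} V.~Guedj, A.~Zeriahi, \emph{The weighted Monge--Amp\`ere energy of quasiplurisubharmonic functions}, J. Funct. Anal. 250 (2007).

\bibitem{Ha} M.~Harris, \emph{Functorial properties of toroidal compactifications of locally symmetric varieties}, Proc. London Math. Soc. 59 (1989).

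\bibitem{Ko} J.~Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, in Algebraic Geometry, Sendai 1985, Adv. Stud. Pure Math. 10 (1987).

\bibitem{LRRS} R.~L\"ark\"ang, H.~Raufi, J.~Ruppenthal, M.~Sera, \emph{Chern forms of singular metrics on vector bundles}, Adv. Math. 326 (2018).

\bibitem{Ma} V.~Maillot, \emph{G\'eom\'etrie d'Arakelov des vari\'et\'es toriques et fibr\'es en droites int\'egrables}, M\'em. Soc. Math. France 80 (2000).

\bibitem{Mo} A.~Moriwaki, \emph{Intersection pairing for arithmetic cycles with degenerate Green currents}, arXiv:math/9803054.

\bibitem{Mou} C.~Mourougane, \emph{Computations of Bott--Chern classes on $\PP(E)$}, Duke Math. J. 124 (2004); arXiv:math/0305236.

\bibitem{Mu} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

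\bibitem{Xi} M.~Xia, \emph{Non-pluripolar products on vector bundles and Chern--Weil formulae}, arXiv:2210.15342.

\end{thebibliography}

\end{document}
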